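\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{conj}{Conjecture}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\qed}{$\quad\Box$\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\Fr}{\mathcal{F}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\ep}{\varepsilon}
\newcommand{\pt}{\partial}
\newcommand{\gc}{g_{\rm can}}

\title{\bf Superintegrable models on riemannian surfaces,\\ with and without a Killing vector,\\ with integrals of any degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all riemannian surfaces of revolution whose geodesic flow is superintegrable (SI) through an integral polynomial in the momenta, whatever its degree, and we give generators for the algebra of all their integrals. On $\Sp$ the answer is an explicit list of Zoll metrics, which solves a problem of Bolsinov, Konyaev and Matveev.

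We then drop the Killing vector. For every $n\geq3$ we construct real-analytic Zoll metrics on $\Sp$ with an integral of degree $n$ and no non-trivial integral of lower degree. For odd $n$ they are SI. Hence the conjecture of Kozlov and Fomenko fails even among analytic SI metrics.
\end{abstract}

\noindent MSC 2020 numbers: 37J35, 53C22, 53D25, 70H06.

\tableofcontents

\section{Introduction}
Geodesic flows whose simplest integrals have high degree in the momenta are hard to find. The following statement, recorded in \cite[p.~663]{BF} (see also \cite{BKF}), was proposed as an explanation.

\begin{conj}[Kozlov and Fomenko]\label{KF}
If the geodesic flow of a riemannian metric on $\Sp$ has a non-trivial polynomial integral, then it has one of degree at most $4$.
\end{conj}

Kiyohara \cite{Ki} constructed $C^\infty$ Zoll metrics with integrals of arbitrary degree. Matveev \cite{Ma} proved that they are not SI and have no integral of lower degree, which disproves the conjecture in the smooth category. To our knowledge no analytic counterexample was known, nor any SI metric on $\Sp$ without a Killing vector.

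Much more is known on surfaces of revolution. An extra quadratic integral leads to metrics of Koenigs \cite{Ko}. The cubic case was analyzed by Matveev and Shevchishin \cite{MS} and made explicit in \cite{VDS}, and the quartic case was studied by Novichkov \cite{No}. Valent constructed families of every degree, first with integrals polynomial in the ignorable coordinate \cite{V1} (the affine case), then with integrals exponential in it \cite{V2,V3}. Those of \cite{V3} include Zoll metrics on $\Sp$ of every odd degree. These families come from an ansatz and are not exhaustive. Dullin, Matveev, Palshin and Scapucci \cite{DMPS} recently gave the complete list of Zoll metrics of revolution with a cubic integral. The same question in degree $\geq4$ is Problem 49 of \cite{BKM}.

The aim of this article is to complete the theory on surfaces of revolution and then to remove the symmetry. It has two Parts.

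In Part I we find all SI metrics with a Killing vector, together with all their integrals, locally (Theorem \ref{local}) and on $\Sp$ (Theorem \ref{sphere}). This contains Theorems 1 and 2 of \cite{V1} and solves Problem 49. The use of the eigenvalues of $\{P_y,\cdot\}$ comes from \cite{MS}. The product of two opposite eigenvectors is exploited in \cite{V3,DMPS}. The reduced equations are those of classical ladder functions, solved in low degree in \cite{Mq,MSW}. We solve them in all degrees by factoring the integral, or by expanding it in partial fractions.

In Part II we construct, for each $n\geq3$, analytic Zoll metrics on $\Sp$ whose lowest non-trivial integral has degree exactly $n$, and which are SI when $n$ is odd (Theorem \ref{main}). We also show that every odd polynomial is tangent to a curve of SI metrics through the round one (Theorem \ref{tangent}). The way Zoll metrics are produced, from holomorphic discs bounded by a Lagrangian surface, is due to LeBrun and Mason \cite{LM1,LM2}; see \cite{BP} for a formulation by fibrewise holomorphic integrals. We reprove the case we need. Our contribution is to choose the Lagrangian so that polynomial integrals appear, and to bound their degree from below.

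Throughout, an {\em integral} is a polynomial in the momenta, with smooth complex coefficients, which commutes with the hamiltonian $H$. Its homogeneous components are integrals. It is {\em trivial} if it is a polynomial in $H$. A metric is SI if there are two integrals which, together with $H$, are functionally independent on some open set. It is {\em Zoll} if all its geodesics are closed. We use the classical fact that on a connected surface the integrals of a given degree form a finite-dimensional space (see \cite{Kr}).

\part{Metrics with a Killing vector}

\section{The two differential equations}
Away from the zeroes of a Killing vector $\pt_y$ we can use the coordinates of \cite{V1}:
\begin{equation}\label{met}
g=\frac{dx^2}{a^2}+\frac{dy^2}{a},\qquad H=\Pi^2+a\,P_y^2,\qquad \Pi=a\,P_x .
\end{equation}
Here $x$ and $y$ range over open intervals $I$ and $J$, and $a(x)>0$ is smooth. A constant $a$ gives the flat metric, so {\em we assume that $a$ is not constant}. A prime denotes $\pt_x$, and $\{P_y,S\}=\pt_yS$.

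Setting $P_y=1$ identifies homogeneous polynomials of degree $m$ with polynomials in $\Pi$ of degree $\leq m$. Hamilton's equations become $\dot x=2a\Pi$, $\dot y=2a$, $\dot\Pi=-aa'$. Hence $S$ is an integral iff
\[
(\pt_y+D)S=0,\qquad D=\Pi\,\pt_x-\tfrac12\,a'\,\pt_\Pi .
\]
Any polynomial in $\Pi$ is uniquely written $U+\Pi B$, with $U$ and $B$ polynomials in $H$. With derivatives taken at fixed $H$,
\begin{equation}\label{DUB}
D(U+\Pi B)=\Pi\,U'+(H-a)B'-\tfrac12\,a'B .
\end{equation}

\begin{prop}\label{red}
An integral independent of $y$ is a polynomial in $H$ and $P_y$ with constant coefficients. The metric (\ref{met}) is SI iff one of the following equations has a polynomial solution:
\begin{align}
DQ&=-\lambda\,Q, & &\lambda\in\C\setminus\{0\},\quad Q\neq0,\label{E}\\
(H-a)B'-\tfrac12\,a'B&=-G(H), & &G\in\C[H]\setminus\{0\}.\label{A}
\end{align}
\end{prop}

\pf If (\ref{DUB}) vanishes, then $U'=0$ and $((H-a)B^2)'=0$. So $(H-a)B^2$ is a fixed polynomial in $H$ which vanishes at every value of $a$. Hence $B=0$, which proves the first claim.

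It follows that $g$ is SI iff $\pt_y$ acts non-trivially on the integrals of some degree. If it has an eigenvalue $\lambda\neq0$, an eigenvector $e^{\lambda y}Q$ gives (\ref{E}). Otherwise it is nilpotent, and there is an integral $U+\Pi B+yG(H)$ with $G\neq0$, which gives (\ref{A}). Conversely, solutions of these equations give the integrals $e^{\lambda y}Q$ and $\Pi B+yG$. \qed

\begin{lem}\label{indep}
The functions $a^i$ and $(b-a)^{1/2-l}$ of the variable $a$, where $i,l\geq0$ are integers and $b\in\C$, are linearly independent on any interval.
\end{lem}

\pf Continue a linear relation analytically around one point $b$. Only the terms attached to $b$ change sign, so their sum vanishes separately. \qed

\section{The local structure in the exponential case}
\begin{prop}\label{expo}
If (\ref{E}) has a solution $Q$, then $a$ is analytic. Moreover there are distinct $b_j\in\C$, integers $n_j\geq1$ and analytic functions $w_j:I\to\C$ such that
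\begin{equation}\label{xE}
\lambda\,x=\sum_j n_j\,w_j+{\rm const},\qquad w_j^2=b_j-a,
\end{equation}
and $Q=C(H)\prod_j(\Pi-w_j)^{n_j}$ with $C\in\C[H]$. Conversely, if (\ref{xE}) holds, every such $Q$ solves (\ref{E}).
\end{prop}

\pf If $w^2=b-a$, then $D(\Pi-w)=-w'\,(\Pi-w)$. This gives the converse.

Let $Q=\sum_{i\leq m}q_i\Pi^i$ solve (\ref{E}), with $q_m\not\equiv0$. The two top coefficients of (\ref{E}) give $q_m'=0$ and $q_{m-1}'=-\lambda q_m$. We normalize $q_m=1$. The roots $p_1,\dots,p_m$ of $Q$ then satisfy
\begin{equation}\label{sump}
p_1+\dots+p_m=\lambda\,x+c .
\end{equation}
The polynomial $Q^*(\Pi)=Q(-\Pi)$ satisfies $DQ^*=\lambda Q^*$. By Proposition \ref{red} there are constants $\beta_i$ with
\[
(-1)^mQQ^*=\prod_{i=1}^m(H-\beta_i).
\]
So at each $x$, after reordering, $p_i^2=\beta_i-a$.

A smooth function of one variable which solves a non-trivial polynomial equation with analytic coefficients is analytic. Indeed, on each side of a point it is a convergent Puiseux series, and by smoothness both series are its Taylor series. Now (\ref{sump}) gives the non-trivial polynomial relation
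\[
\prod_{\pm}\Big(\lambda x+c-\sum_i\pm\sqrt{\beta_i-a}\Big)=0
\]
between $x$ and $a$, so $a$ is analytic. The $q_i$ are, up to sign, symmetric functions of the $p_i$, so they solve monic equations with coefficients polynomial in $a$. They are therefore analytic too.

Divide $Q$ by factors $H-b$ as long as possible. The quotient still solves (\ref{E}), so we may assume that $Q$ has no such factor. Let $b_j$ be the distinct values among the $\beta_i$, and $n_j$ their multiplicities. The remainder of $Q$ modulo $H-b_j$ is analytic and non-zero. Hence, for $x$ outside a discrete set, exactly one square root of $b_j-a$ is a root of $Q$, and its multiplicity is $n_j$.

Define $n_jw_j$ as the sum, with multiplicities, of the roots of $Q$ whose square is $b_j-a$. These roots never meet the other ones, so $w_j$ is analytic by the residue theorem. The identities $w_j^2=b_j-a$ and $Q=\prod(\Pi-w_j)^{n_j}$ hold on a dense set, hence everywhere. Finally (\ref{sump}) becomes (\ref{xE}). \qed

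\section{The local structure in the affine case}
\begin{prop}\label{aff}
Equation (\ref{A}) has a solution iff $a'$ never vanishes and
\begin{equation}\label{xA}
x=p(a)+\sum_j\sum_{l=0}^{k_j-1}c_{jl}\ \pt_b^l\,\frac1{\sqrt{b-a}}\,\Big|_{b=b_j},
\end{equation}
where $p$ is a polynomial, the $b_j\in\C\setminus a(I)$ are distinct, and $c_{j,k_j-1}\neq0$. In that case
\begin{equation}\label{tau}
\tau=2\int_0^\Pi \frac{dp}{da}(H-t^2)\,dt-\sum_{j,l}c_{jl}\ \pt_b^l\,\frac{\Pi}{(H-b)\sqrt{b-a}}\,\Big|_{b=b_j}
\end{equation}
satisfies $D\tau=-1$, and a solution is $G=\prod_j(H-b_j)^{k_j}$, $\ \Pi B=G\tau$.
\end{prop}

\pf A direct computation gives
\begin{equation}\label{blocks}
D\Big(2\int_0^\Pi\frac{dp}{da}(H-t^2)\,dt\Big)=-\big(p(a)\big)',\qquad
D\Big(\frac{-\Pi}{(H-b)\sqrt{b-a}}\Big)=-\Big(\frac1{\sqrt{b-a}}\Big)'.
\end{equation}
Differentiating the second identity in $b$ and summing, we see that (\ref{xA}) implies $D\tau=-1$, hence (\ref{A}).

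Conversely, take a solution with $G$ of least degree. We claim that no root $b$ of $G$ is a value of $a$. Since $((H-a)B^2)'=-2GB$, the function $(b-a)B(x,b)^2$ is constant. If $b\in a(I)$ this constant is zero, so $B(\cdot,b)=0$ on the non-empty open set $\{a\neq b\}$. In the interior of $\{a=b\}$, equation (\ref{A}) reads $(H-b)B'=-G$, so $B''=0$ there. By density $B''(\cdot,b)=0$ on $I$, and so $B(\cdot,b)=0$ on $I$. Then $H-b$ divides both $B$ and $G$, against minimality. This proves the claim. Putting $H=a(x)$ in (\ref{A}) now gives $\frac12a'B(x,a)=G(a)\neq0$, so $a'$ never vanishes.

Next consider any rational function $u$ of $H$, with poles among the roots of $G$, such that
\[
D(\Pi u)=(H-a)u'-\tfrac12a'u=-\psi'(x)
\]
for some function $\psi$. The function $u=B/G$ is one, with $\psi=x$.

If $u$ has a pole of order $l+1$ at $b$, its leading coefficient $v$ solves $(b-a)v'=\frac12a'v$, so $v={\rm const}/\sqrt{b-a}$. We lower the order by subtracting a multiple of $\pt_b^l$ of the second identity (\ref{blocks}).

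If $u$ grows like $vH^i$ with $i\geq0$, then $v'=0$. For $p=a^{i+1}$ the first expression in (\ref{blocks}) is $\Pi$ times a polynomial in $H$ of degree $i$, with leading coefficient $2(i+1)\int_0^1(1-t^2)^idt\neq0$. So we can lower $i$ as well.

After finitely many subtractions $u$ has no pole and vanishes at infinity. Then $u=0$ and the remaining $\psi$ is constant, which is (\ref{xA}). \qed

With $d=\deg p$ (and $d=0$ if $p$ is constant), the polynomials
\begin{equation}\label{S12}
S_1=yG+\Pi B,\qquad S_2=\tfrac12\,y^2G+y\,\Pi B-\int B\,dx
\end{equation}
are integrals by (\ref{DUB}). Their degree in $\Pi$ is $m=2\sum k_j+\max(2d-1,0)$. We make $S_1$, $S_2$ and $G$ homogeneous of degree $m$; thus $G$ acquires the factor $P_y^{2d-1}$ when $d\geq1$.

We can now state the local classification. Derivatives with respect to $P_y$ are taken at fixed $H$.

\begin{thm}\label{local}
Let $a$ be smooth and non-constant. The metric (\ref{met}) is SI iff (\ref{xE}) holds for some $\lambda\neq0$, or (\ref{xA}) holds. The two cases exclude each other, and in both $a$ is analytic.
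\begin{enumerate}
\item In case (\ref{xE}), rescale $\lambda$ so that the $n_j$ have no common divisor. Then $\lambda^2$ is real. The algebra of all integrals is generated by $H$, $P_y$ and
\[
S_\pm=e^{\pm\lambda y}\prod_j(\Pi\mp w_jP_y)^{n_j},\qquad\mbox{of degree}\quad m=\sum_jn_j .
\]
With $R=\prod_j(H-b_jP_y^2)^{n_j}$ we have
\[
S_+S_-=R,\qquad\{P_y,S_\pm\}=\pm\lambda S_\pm,\qquad\{S_+,S_-\}=-\lambda\,\frac{\pt R}{\pt P_y}.
\]
\item In case (\ref{xA}) the algebra of all integrals is generated by $H$, $P_y$ and the integrals (\ref{S12}), of degree $m=2\sum k_j+\max(2d-1,0)$. The quantity $R=S_1^2-2GS_2$ is a polynomial in $H$ and $P_y$, and
\[
\{P_y,S_1\}=G,\qquad\{P_y,S_2\}=S_1,\qquad\{S_1,S_2\}=\frac{\pt G}{\pt P_y}\,S_2+\frac12\,\frac{\pt R}{\pt P_y}.
\]
\end{enumerate}
In particular, $m$ is the least degree of an integral independent of $H$ and $P_y$.
\end{thm}

\pf The first statements follow from Propositions \ref{red}--\ref{aff} and Lemma \ref{indep}. In both cases $R$ is an integral independent of $y$, so Proposition \ref{red} applies to it. The last bracket follows by taking the bracket of the relation defining $R$ with $S_+$, respectively $S_1$. It remains to prove that we have all the integrals.

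{\em Case 1.} Suppose that $\pt_y$ is not diagonalizable. Then there is an integral $e^{\mu y}(Q_0+yQ_1)$ with $Q_1\neq0$. Multiplying it by the integral $e^{-\mu y}Q_1^*$ produces a solution of (\ref{A}), which is excluded. So it is enough to consider eigenvectors $e^{\mu y}Q$ with $\mu\neq0$.

Proposition \ref{expo} gives a second relation $\mu x=\sum\tilde n_j\tilde w_j+{\rm const}$. By Lemma \ref{indep} it involves the same $b_j$, and $\tilde n_j\tilde w_j=(\mu/\lambda)\,n_jw_j$. So all the $(\mu/\lambda)n_j$ are integers, and $k=\mu/\lambda$ is an integer. The eigenvector is therefore $C(H)S_\pm^{|k|}$. Since $\bar\lambda$ is an eigenvalue too, $\bar\lambda=\pm\lambda$.

{\em Case 2.} Now $\pt_y$ is nilpotent. A homogeneous integral $S$ is a polynomial in $y$, of degree $N$ say. Its leading coefficient $f$ is an integral, hence a polynomial in $H$ and $P_y$. The integral $G^NS-fS_1^N$ has lower degree in $y$. By induction, and using $S_1^2=2GS_2+R$, we get for some $M$
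\begin{equation}\label{GM}
G^MS=\sum_i(f_i+g_iS_1)\,S_2^i ,
\end{equation}
where $f_i,g_i\in\C[H,P_y]$ are homogeneous in the momenta.

Let $\ell$ be one of the factors $H-b_jP_y^2$ or $P_y$ of $G$. It vanishes at the two complex points $(\Pi,P_y)=(\pm\sqrt{b_j-a},1)$, respectively $(\pm1,0)$. By (\ref{tau}), at these points $S_1=\pm\kappa$ for a constant $\kappa\neq0$, and $S_2=\pm\kappa y$ plus a function of $x$. Suppose that $\ell$ divides an expression like the right side of (\ref{GM}). As $y$ is arbitrary, $f_i\pm\kappa g_i=0$ at these points. So $\ell$ divides every $f_i$ and $g_i$ in $\C[H,P_y]$. We can thus cancel the factors of $G^M$ in (\ref{GM}) one at a time. \qed

\noindent{\bf Remark:} Theorems 1 and 2 of \cite{V1} correspond to (\ref{xA}) with real $b_j$, all $k_j=1$ and $d\leq1$. Formula (\ref{tau}) supplies the integrals for multiple or complex roots, and Theorem \ref{local} gives the Poisson algebra; both were left open there. The metrics with $d\geq2$, such as $x=a^d$, lie outside the ansatz of \cite{V1}.

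\section{The globally defined metrics on the sphere}
\begin{thm}\label{sphere}
A smooth metric on $\Sp$ with a non-zero Killing vector is SI iff, up to isometry and a constant factor,
\begin{equation}\label{zoll}
g=A^2\,d\theta^2+\sin^2\theta\,dy^2,\qquad A=1+\cos\theta\sum_{j=1}^s\frac{c_j}{\sqrt{1-b_j\sin^2\theta}},
\end{equation}
with $\theta\in[0,\pi]$, $y\in\R/2\pi\mathbb Z$, $s\geq0$ and principal square roots, where
\begin{enumerate}
\item the $b_j\in\C\setminus[1,\infty)$ are distinct;
\item the $c_j$ are non-zero rational numbers and $\sum c_j=0$;
\item the set of pairs $(b_j,c_j)$ is stable under complex conjugation, and $A>0$.
\end{enumerate}
These metrics are analytic and Zoll. Let $k$ be the least common denominator of the $c_j$. All integrals are generated by $H$, $P_y$, $S_+$ and $\overline{S_+}$, where
\begin{equation}\label{Splus}
S_+=e^{iky}\big(\Pi+i\cot\theta\,P_y\big)^k\prod_{j=1}^s\Big(\Pi+i\,{\rm sgn}(c_j)\frac{\sqrt{1-b_j\sin^2\theta}}{\sin\theta}\,P_y\Big)^{k|c_j|},\qquad\Pi=\frac{P_\theta}{A}.
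\end{equation}
The least degree of an extra integral is $m=k\,(1+\sum|c_j|)$.
\end{thm}

\pf The isometry group contains a circle. So $g=dr^2+\rho(r)^2dy^2$, with $y\in\R/2\pi\mathbb Z$ and $d\rho/dr=\pm1$ at the two poles. This is (\ref{met}) with $a=\rho^{-2}$ and $dx=a\,dr$, and $a\to\infty$ at both ends of $I$. We rescale $g$ so that $\min a=1$.

Suppose that $g$ is SI. Since $a$ has a critical point, (\ref{xE}) holds, and we take the $n_j$ without common divisor. Suppose some $w_j$ vanishes at a point. Then $b_j$ is real, and the analytic function $w_j$ has a real square, so it is everywhere real or everywhere imaginary. It is imaginary because $a\to\infty$. Hence $a\geq b_j$, and $b_j=1$.

At a critical point of $a$ we have $w_jw_j'=0$ for all $j$, while $\sum n_jw_j'=\lambda\neq0$. So one of the $w_j$ has a simple zero there. We label it $w_0$; then $b_0=1$, and the other $b_j$ lie outside $[1,\infty)$. Thus every critical point of $a=1+(iw_0)^2$ is a non-degenerate minimum, and there is only one. It follows that $iw_0$ is a diffeomorphism from $I$ onto $\R$.

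Changing the signs of $\lambda$ and of all the $w_j$ if necessary, we define an increasing coordinate $\theta\in(0,\pi)$ by $iw_0=\cot\theta$. Then
\[
a=\frac1{\sin^2\theta},\qquad iw_j=\epsilon_j\,\frac{\sqrt{1-b_j\sin^2\theta}}{\sin\theta},\qquad\epsilon_j=\pm1\quad(j\geq1).
\]
Put $A=dr/d\theta$, so that $dx=A\,d\theta/\sin^2\theta$. The derivative of (\ref{xE}) reads
\begin{equation}\label{lamA}
\lambda A=i\Big(n_0+\cos\theta\sum_{j\geq1}\frac{\epsilon_jn_j}{\sqrt{1-b_j\sin^2\theta}}\Big).
\end{equation}
Smoothness at the poles requires $A(0)=A(\pi)=1$, that is, $\lambda=in_0$ and $\sum\epsilon_jn_j=0$. This is (\ref{zoll}) with $c_j=\epsilon_jn_j/n_0$ and $k=n_0$. Since $A$ is real, Lemma \ref{indep} gives the stability under conjugation.

Conversely, let $A$ be as in the statement. Then $A-1$ is an odd analytic function of $\cos\theta\in[-1,1]$ which vanishes at $\pm1$. So $g$ is an analytic metric on $\Sp$, and it is Zoll by \cite[Corollary 4.16]{Be}. Relation (\ref{lamA}) holds with $\lambda=ik$, so Theorem \ref{local} applies and gives (\ref{Splus}).

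It remains to extend $S_+$ to the poles. Since $\sum c_j=0$, near $\theta=0$ it is a product of $m$ factors
\[
e^{i\epsilon y}\Big(\frac{P_\theta}A+i\epsilon\,\frac{v\,P_y}{\sin\theta}\Big)=e^{i\epsilon y}\Big(P_\theta+\frac{i\epsilon P_y}{\sin\theta}\Big)+e^{i\epsilon y}\sin\theta\,\big(f_1\sin\theta\,P_\theta+f_2\,P_y\big).
\]
Here $\epsilon=\pm1$, and $v,f_1,f_2$ are analytic functions of $\sin^2\theta$, with $v=1$ at the pole. In the coordinate $\zeta=\tan(\theta/2)e^{i\epsilon y}$ the first term is $(1+|\zeta|^2)P_{\bar\zeta}$, and the second term is analytic as well. The other pole is treated by $\theta\to\pi-\theta$, which changes each $c_j$ into $-c_j$. \qed

\noindent{\bf Remarks:}
\begin{enumerate}
\item The metrics of \cite{V3} are those with integer $c_j$ and real $b_j$, and $m$ is then odd. Even degrees need an even $k$. Taking $c_1=-c_2=1/(m-2)$, with $b_1,b_2$ real and close, realizes every $m\geq3$. The value $m=2$ never occurs.
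\item The metrics (\ref{zoll}) are $C^\infty$-dense among Zoll metrics of revolution. Indeed, by \cite[Corollary 4.16]{Be} the latter are given by $A=1+\cos\theta\;\eta(\sin^2\theta)>0$, with $\eta\in C^\infty[0,1]$ and $\eta(0)=0$. The closed span of the functions $(1-bt)^{-1/2}-1$, $-\frac12<b<\frac12$, contains every $t^i$ with $i\geq1$, as one sees by differentiating in $b$.
\end{enumerate}

\part{Metrics on the sphere without a Killing vector}

\section{Zoll metrics from the complex sphere}
The unit sphere $\Sp$ is the real part of
\[
X=\{z\in\C^3:\ z\cdot z=1\}.
\]
This surface carries the holomorphic area form $\Upsilon_z(u,v)=\det(z,u,v)$ and the bracket $\{f,K\}=\det(z,\nabla f,\nabla K)$. In this Part, braces denote this bracket. The map $z\to-z$ changes the sign of $\Upsilon$.

Let $K_1,\dots,K_N$ be odd holomorphic functions on a neighbourhood of $\Sp$ in $X$. Let $\varphi_\ep$ be the composition of the time $\ep$ flows of the vector fields $f\mapsto\{f,K_i\}$. For small $\ep$ it is defined near $\Sp$, preserves $\Upsilon$ and commutes with $z\to-z$. We put
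\[
K=\sum K_i,\qquad\xi=\pt_\ep\varphi_\ep\big|_{\ep=0}=\nabla K\times z,\qquad h={\rm Im}\,K\big|_{\Sp}.
\]
From now on $\ep$ is real and small.

Let $\Fr$ be the space of direct orthonormal frames $e=(e_1,e_2,e_3)$ of $\R^3$, fibred over $\Sp$ by $e_3$. The circle acts on it by
\[
r_\theta e=(\cos\theta\,e_1+\sin\theta\,e_2,\ -\sin\theta\,e_1+\cos\theta\,e_2,\ e_3),
\]
with generator $V$. The {\em mode} $u_j$ of a function or form $u$ is its component satisfying $r_\theta^*u_j=e^{ij\theta}u_j$. For instance $\nu=e_1+ie_2$ has mode $-1$. We write $\PP_m$ for the projection on the modes $j<-m$, and use the same terms for Fourier series in $\theta$.

\begin{prop}\label{discs}
There are maps $\gamma_\ep:\Fr\to\Sp$ and $\sigma_\ep:\Sp\to\R$, jointly analytic in $\ep$ and the point, with $\gamma_0=e_1$, $\sigma_0=0$ and $\gamma_\ep\circ r_\pi=-\gamma_\ep$, such that $Z=\varphi_\ep\circ\gamma_\ep$ has only modes $\geq-1$ and
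\[
Z_{-1}=\tfrac12\,e^{\sigma_\ep(e_3)}\,\nu .
\]
Moreover, with $c(\theta)=\cos\theta\,e_1+\sin\theta\,e_2$,
\begin{equation}\label{var}
\pt_\ep\sigma_\ep(e_3)\big|_{\ep=0}=\frac1{2\pi}\int_0^{2\pi}dh_{c(\theta)}(e_3)\,d\theta .
\end{equation}
\end{prop}

\pf Fix $e$ and write $c_\theta=dc/d\theta$. Let $s$ and $t$ be small real elements of the Banach algebra $W^{1,2}(\mathbb S^1)$, where $s$ has only even modes and $t$ only odd modes. Define
\[
\Gamma=\sqrt{1-s^2-t^2}\;c+s\,c_\theta+t\,e_3,\qquad z=\varphi_\ep(\Gamma),\qquad\ell=\log\big(e^{i\theta}\,z\cdot\bar\nu\big).
\]
The loop $\Gamma$ lies on $\Sp$. The functions $\Gamma$ and $z$ have odd modes, and $\ell$ has even modes. We impose
\begin{equation}\label{RH}
\PP_0(z\cdot e_3)=0,\qquad\PP_0\,\ell=0,\qquad{\rm Im}\,\ell_0=0 .
\end{equation}
These equations are analytic in $(\ep,e,s,t)$. They hold at $\ep=0$, $s=t=0$, because $c\cdot\bar\nu=e^{-i\theta}$. Their linearization in $(s,t)$ at that point is
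\[
(s,t)\mapsto(\PP_0t,\ -i\,\PP_0s,\ -s_0).
\]
This is an isomorphism onto (negative odd modes)\,$\oplus$\,(negative even modes)\,$\oplus\,\R$, since the mean and the negative modes of a real function can be prescribed freely and determine it.

As $\Fr$ is compact, the implicit function theorem gives a unique small solution $\Gamma_{\ep,e}$, analytic in $(\ep,e)$. By uniqueness, $\Gamma_{\ep,r_\alpha e}(\theta)=\Gamma_{\ep,e}(\theta+\alpha)$. We set $\gamma_\ep(e)=\Gamma_{\ep,e}(0)$ and $\sigma_\ep=\ell_0$. Then $Z(r_\theta e)=z(\theta)$, and $\sigma_\ep$ depends only on $e_3$.

By (\ref{RH}), $z\cdot e_3$ has modes $\geq1$, and $z\cdot\bar\nu=e^{-i\theta}e^{\ell}$ has modes $\geq-1$ with leading coefficient $e^{\sigma_\ep}$. The equation $z\cdot z=1$ gives
\[
z\cdot\nu=\big(1-(z\cdot e_3)^2\big)\,e^{i\theta}e^{-\ell},
\]
which has modes $\geq1$. The claims on $Z$ now follow from
$z=\frac12(z\cdot\bar\nu)\,\nu+\frac12(z\cdot\nu)\,\bar\nu+(z\cdot e_3)\,e_3$.

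Finally, at $\ep=0$ we have $\pt_\ep\ell=-i\,(\pt_\ep s+\xi(c)\cdot c_\theta)$ and $\xi(c)\cdot c_\theta=dK_c(e_3)$. Taking the real part of the mean gives (\ref{var}). \qed

For small $\ep$ the map $\gamma_\ep$ is, like $\gamma_0$, a fibration by circles. We define
\[
g_\ep=e^{2\sigma_\ep}\gc ,
\]
where $\gc$ is the round metric. We identify $\Fr$ with the unit cotangent bundle of $g_\ep$ by $e\mapsto(e_3,e^{\sigma_\ep}e_2)$. The Liouville form is then $\alpha=e^{\sigma_\ep}\,e_2\cdot de_3$.

\begin{prop}\label{geod}
The orbits of the geodesic flow of $g_\ep$ are the fibres of $\gamma_\ep$. In particular $g_\ep$ is Zoll.
\end{prop}

\pf We omit the index $\ep$. The closed form $\Omega=\gamma^*\Upsilon$ is real, and it equals $Z^*\Upsilon$ because $\varphi$ preserves $\Upsilon$. Consider the real form
\[
\beta=\iota_V\Omega=(Z\times VZ)\cdot dZ .
\]
Since $Z=Z_{-1}+Z_1+Z_3+\cdots$, the product $Z\times VZ$ has only even modes $\geq0$, and its mode $0$ is $2i\,Z_{-1}\times Z_1$. So $\beta$ has only odd modes $\geq-1$. Being real, it has only the modes $\pm1$, and
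\[
\beta_{-1}=2i\det(Z_{-1},Z_1,dZ_{-1}).
\]
The mode $0$ of $Z\cdot Z=1$ gives $Z_1\cdot\nu=e^{-\sigma}$. As $e_3\times\nu=-i\nu$, we get $\det(\nu,Z_1,e_3)=-ie^{-\sigma}$. Since $\nu\cdot d\nu=0$, we have $dZ_{-1}\equiv\frac12e^\sigma(e_3\cdot d\nu)\,e_3$ modulo $\nu$. Therefore $\beta_{-1}=\frac12e^\sigma\,e_3\cdot d\nu$, and
\[
\beta=-e^\sigma\,e_1\cdot de_3=L_V\alpha .
\]
It follows that $L_V(\Omega-d\alpha)=d\beta-d\beta=0$. So $\Omega-d\alpha$ is invariant under the circle, while $r_\pi$ changes its sign. Hence $d\alpha=\Omega$. The geodesic vector field spans $\ker d\alpha=\ker d\gamma$. \qed

A function on $\Fr$ is the restriction of a polynomial of degree $\leq m$ in the momenta iff its modes lie in $[-m,m]$. If such a function has the form $f\circ\gamma_\ep$, then so do its even and odd parts. Made homogeneous by powers of $H$, they are integrals of degree $\leq m$. This gives the key fact.

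\begin{prop}\label{poly}
Let $F$ be a polynomial of degree $m$ on $X$ which is real on $\varphi_\ep(\Sp)$. Then $(F\circ\varphi_\ep)\circ\gamma_\ep$ extends to an integral of $g_\ep$ of degree $\leq m$.
\end{prop}

\pf This function equals $F\circ Z$, so its modes are $\geq-m$. It is real, so they are also $\leq m$. \qed

\section{A lower bound for the degree}
Let $\mathcal P_m$ be the space of restrictions to $\Sp$ of polynomials of degree $\leq m$. It is the sum of the spaces $\mathcal H_l$ of spherical harmonics with $l\leq m$.

\begin{prop}\label{obst}
Suppose that $g_\ep$ has a non-trivial integral of degree $\leq m$ for a sequence of non-zero values $\ep\to0$. Then there is a real non-constant $f\in\mathcal P_m$ with $\{f,h\}\in\mathcal P_m$.
\end{prop}

\pf Along the sequence we have real non-constant smooth functions $f_\ep$ on $\Sp$ such that $u_\ep=f_\ep\circ\gamma_\ep$ has its modes in $[-m,m]$. We normalize $f_\ep$ to have mean $0$ and $L^2$ norm $1$.

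The functions with modes in $[-m,m]$ are the sections of a vector bundle of finite rank over $\Sp$. On them the geodesic vector field is a first order operator which depends smoothly on $\ep$. Its symbol at a covector $\eta\neq0$ is multiplication by $e^{-\sigma_\ep}\eta(e_2)$, which is injective. By elliptic estimates the $u_\ep$, hence the $f_\ep$, are bounded in every $C^r$ norm. Passing to a subsequence, $f_\ep\to f$ in $C^\infty$, with $f$ real and non-constant.

For complex functions $\psi$ on $\Sp$ put $T\psi=\PP_m(\psi\circ\gamma_0)$. This operator commutes with the rotations of $\R^3$, so it maps the spaces $\mathcal H_l$ into mutually orthogonal subspaces of $L^2(\Fr)$. It vanishes on $\mathcal H_l$ for $l\leq m$. For $l>m$ it does not vanish on $(z_1-iz_2)^l$, so it is injective on $\mathcal H_l$ by irreducibility.

Now $\PP_m(f_\ep\circ\gamma_\ep)=0$. In the limit $Tf=0$, so $f\in\mathcal P_m$. With $\dot\gamma=\pt_\ep\gamma_\ep|_{\ep=0}$ we also get
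\[
\frac{Tf_\ep}{\ep}=-\PP_m\,\frac{f_\ep\circ\gamma_\ep-f_\ep\circ\gamma_0}{\ep}\ \longrightarrow\ -\PP_m\big(df(\dot\gamma)\big).
\]
On the other hand, regard $f$ as a polynomial on $X$. Then $\PP_m(f\circ\varphi_\ep\circ\gamma_\ep)=0$ for all small $\ep$, by Proposition \ref{discs}. Differentiating at $\ep=0$ gives
\[
\PP_m\big(df(\dot\gamma)\big)+T\{f,K\}=0 .
\]
Hence $T(f_\ep/\ep)\to T\{f,K\}$. For each $l>m$, the component of $\{f,K\}$ in $\mathcal H_l$ is thus the limit of the components of $f_\ep/\ep$, and so it is real. Therefore $\{f,h\}={\rm Im}\,\{f,K\}$ lies in $\mathcal P_m$. \qed

To use this we look at leading terms. Put $z_\pm=z_1\pm iz_2$, so that on $X$
\[
z_+z_-+z_3^2=1,\qquad\{z_3,z_\pm\}=\mp iz_\pm,\qquad\{z_+,z_-\}=-2iz_3 .
\]
Let $f$ be a polynomial function on $X$ of exact degree $d$. Substituting $(z_+,z_-,z_3)=(u^2,-v^2,uv)$ in its part of degree $d$ gives a non-zero binary form $\hat f$ of degree $2d$. This form is well defined and depends multiplicatively on $f$.

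\begin{lem}\label{lead}
Let $F$ have degree $n$, and suppose that $\hat F$ has a simple linear factor. If $f$ has degree $d$ with $1\leq d<n$, then $\{f,F\}$ has degree exactly $n+d-1$.
\end{lem}

\pf By the brackets above, the part of degree $n+d-1$ of $\{f,F\}$ corresponds to $\frac i2(\hat f_u\hat F_v-\hat f_v\hat F_u)$. If this vanishes, Euler's identity shows that $\hat f^{\,n}/\hat F^{\,d}$ is constant. Counting the multiplicity of the simple factor, $n$ divides $d$, which is impossible. \qed

\section{Analytic examples of every degree}
\begin{thm}\label{main}
For every $n\geq3$ there is an analytic family $g_\ep$ of real-analytic Zoll metrics on $\Sp$, with $g_0=\gc$, such that for all small $\ep\neq0$:
\begin{enumerate}
\item $g_\ep$ has a non-trivial integral of degree $n$;
\item $g_\ep$ has no non-trivial integral of degree $<n$, and in particular no Killing vector;
\item if $n$ is odd, $g_\ep$ is SI, by means of integrals of degree $\leq2n-1$.
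\end{enumerate}
\end{thm}

\pf {\em Odd $n$.} Take $K=iz_+^n/n$. Its flow is the polynomial automorphism of $X$
\begin{equation}\label{shear}
\varphi_\ep(z_+,z_-,z_3)=\big(z_+,\ \ z_--2\ep\,z_3z_+^{n-1}-\ep^2z_+^{2n-1},\ \ z_3+\ep\,z_+^n\big).
\end{equation}
The three cartesian components of $\varphi_\ep^{-1}=\varphi_{-\ep}$ are real on $\varphi_\ep(\Sp)$. They are polynomials of degrees $2n-1$, $2n-1$ and $n$. By Proposition \ref{poly}, the three components of $\gamma_\ep$ are integrals of at most these degrees. Since $\gamma_\ep$ is a submersion, $g_\ep$ is SI.

Here $h=(z_+^n+z_-^n)/2n$, and $\hat h=(u^{2n}-v^{2n})/2n$ has simple factors. By Lemma \ref{lead}, $\{f,h\}$ has degree $\geq n$ for every non-constant $f\in\mathcal P_{n-1}$. Proposition \ref{obst}, with $m=n-1$, gives the second statement. The third component of $\gamma_\ep$ then has degree exactly $n$.

{\em Even $n\geq4$.} Put
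\[
q=1+\tfrac14\big(z_+^{n-2}+z_-^{n-2}\big),\qquad h=z_3\sqrt q,\qquad F=h^2=z_3^2\,q,\qquad K=ih .
\]
Since $q$ is even and $q\geq\frac12$ on $\Sp$, the function $K$ is odd and holomorphic near $\Sp$. Its flow preserves $F$, so $F$ is real on $\varphi_\ep(\Sp)$. By Proposition \ref{poly}, $F\circ\gamma_\ep$ is a non-trivial integral of degree $\leq n$.

The form $\hat F=\frac14u^2v^2(u^{2n-4}+v^{2n-4})$ has a simple factor. Suppose that $f\in\mathcal P_{n-1}$ is non-constant and that $p=\{f,h\}$ is a polynomial. Then $\{f,F\}^2=4p^2F$, and $\{f,F\}\neq0$ by Lemma \ref{lead}. Comparing leading forms, every factor of $\hat F$ has even multiplicity, a contradiction. We conclude again by Proposition \ref{obst}. \qed

For $n\geq5$ these are analytic counterexamples to Conjecture \ref{KF}, and for odd $n\geq5$ they are also SI.

Guillemin \cite{Gu} proved that every smooth odd function on $\Sp$ is the first variation of the conformal factor of a family of Zoll metrics. For polynomials, the family can be chosen SI.

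\begin{thm}\label{tangent}
For every real odd polynomial $f$ on $\Sp$ there is an analytic family of real-analytic SI Zoll metrics $e^{2\sigma_\ep}\gc$ with $\sigma_\ep=\ep f+O(\ep^2)$.
\end{thm}

\pf If $h\in\mathcal H_l$, its mean over the circle $z\cdot e_3=t$ is $P_l(t)\,h(e_3)$, where $P_l$ is the Legendre polynomial. So the right side of (\ref{var}) is $P_l'(0)\,h(e_3)$. Since $P_l'(0)\neq0$ for odd $l$, there is a real odd polynomial $h$ for which (\ref{var}) equals $f$.

By irreducibility, the rotated copies of ${\rm Re}\,z_+^l$ span the real harmonics of degree $l$. Hence $h=\sum{\rm Im}\,K_i$, where each $K_i$ is a real multiple of a rotated copy of some $iz_+^l$ with $l$ odd. The flow of each $K_i$ is a polynomial automorphism like (\ref{shear}), and so is their composition $\varphi_\ep$. Proposition \ref{poly}, applied to the components of $\varphi_\ep^{-1}$, shows that $g_\ep$ is SI. \qed

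\section{Conclusion}
With a Killing vector, the classification of SI metrics is now complete in all degrees, both locally and on $\Sp$. Without one, analytic SI metrics on $\Sp$ exist with integrals of arbitrarily high least degree, and their first variations are dense among the odd functions. The following questions are not settled here.
\begin{enumerate}
\item We do not know whether the lowest non-trivial integral of a SI metric on $\Sp$ can have even degree. For even $n$, Theorem \ref{main} gives integrability only.
\item We have no complete list of the SI metrics without a Killing vector. In view of Theorem \ref{tangent} and of the second remark after Theorem \ref{sphere}, one may ask whether they are dense among all Zoll metrics.
\item We have not studied the quantization of these integrals.
\end{enumerate}

\end{document}
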